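\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exm}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\der}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\To}{\longrightarrow}
\newcommand{\st}{\stackrel}
\newcommand{\Ex}{\mathbf{Ex}}
\newcommand{\Der}{\mathbf{Der}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ho}{Ho}
\DeclareMathOperator{\tr}{tr}
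\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\title{Maltsiniotis's first conjecture in higher degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the comparison map $K_n(\C{E})\to K_n(\der\C{E})$, from the $K$-theory of an exact category to that of its triangulated derivator, is bijective for all $n$ if $\C{E}$ is abelian. For general $\C{E}$, injectivity fails in every degree $n\geq2$ and surjectivity fails in every degree $n\geq3$. We determine the kernel for $n=2$. We also show that no space-valued functor of triangulated derivators which is invariant under equivalences recovers Quillen's $K$-theory, and that Maltsiniotis's localization conjecture is false.
\end{abstract}
\maketitle

\section*{Introduction}
\renewcommand{\theequation}{\Alph{equation}}

By the Gillet--Waldhausen theorem, Quillen's $K$-theory of an exact category $\C{E}$ can be computed from the Waldhausen category $C^b(\C{E})$ of bounded complexes. By a theorem of Schlichting \cite{Sch}, it cannot be computed from the triangulated category $D^b(\C{E})$ by a theory satisfying localization. Maltsiniotis \cite{Mal} proposed to use the triangulated derivator $\der\C{E}$, which records the bounded derived categories of diagrams in $\C{E}$ of all finite direct shapes. He defined its $K$-theory and comparison homomorphisms
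$$\rho_n\colon K_n(\C{E})\To K_n(\der\C{E}),\quad n\geq0,$$
and he made three conjectures. The first says that all the $\rho_n$ are isomorphisms. The second is a localization theorem. The third, additivity, was proved by Cisinski and Neeman \cite{CN} and extended by Coley \cite{Col}.

The first conjecture was proved by Maltsiniotis for $n=0$ and by Muro \cite{Mur} for $n=1$. Muro considers, more generally, the comparison homomorphisms
$$\mu_n\colon K_n(\C{W})\To K_n(\der\C{W})$$
of a Waldhausen category $\C{W}$ with cylinders and a saturated class of weak equivalences, and shows that $\mu_0$ and $\mu_1$ are bijective. Raptis \cite{Rap} later proved that $\mu_2$ is surjective. For abelian categories, Garkusha \cite{Gar1} deduced from Neeman's work that $\rho_n$ is split injective. On the negative side, To\"en and Vezzosi \cite{TV} and Muro and Raptis \cite{MR1} found Waldhausen categories for which some $\mu_n$ is not bijective, but these are not of the form $C^b(\C{E})$. It is also proved in \cite{MR1} that the first two conjectures cannot both be true. To our knowledge neither of them had been decided.

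Our main result says that the first conjecture is false in all the remaining degrees. We write $\proj(R)$ for the exact category of finitely generated projective modules over a ring $R$.

\begin{thm}\label{A}\leavevmode
\begin{enumerate}
\item Let $k$ be any field and $\C{E}=\proj(k[x,y]/(x,y)^2)$. Then $\rho_n$ is not injective for any $n\geq2$.
\item There is a finite-dimensional algebra $R$ over a field such that, for $\C{E}=\proj(R)$, $\rho_n$ is not surjective for any $n\geq3$.
\end{enumerate}
\end{thm}

Both ranges are optimal, by the theorems of Muro and Raptis. For abelian categories, on the other hand, the whole conjecture is true.

\begin{thm}\label{B}
Let $\C{E}$ be an abelian category or, more generally, an exact category such that $D^b(\C{E})$ has a bounded $t$-structure. Then $\rho_n$ is an isomorphism for all $n\geq0$.
\end{thm}

This applies, for instance, to $\proj(R)$ for $R$ a regular noetherian ring. We also extend the computation of \cite{Mur} to the next degree, in the same generality.

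\begin{thm}\label{Cc}
For any Waldhausen category $\C{W}$ with cylinders and a saturated class of weak equivalences, the canonical map $|w\C{W}|\to K(\C{W})$ induces an exact sequence
$$\bigoplus_{c\in\C{W}}\pi_2(|w\C{W}|,c)\To K_2(\C{W})\st{\mu_2}\To K_2(\der\C{W})\To0.$$
\end{thm}

We prove these three theorems for the $m$-derivators of \cite{Rap} as well, $m\geq1$. In particular Raptis's connectivity estimate for their comparison maps is sharp, as he expected, and it is sharp already for ordinary rings.

One might hope to save the first conjecture by changing the definition of $K(\der)$. This is impossible, even if localization is not required.

\begin{thm}\label{D}
Let $\Phi$ be a functor from small triangulated derivators to spaces which takes equivalences to weak homotopy equivalences. Then the functors $\C{E}\mapsto K(\C{E})$ and $\C{E}\mapsto\Phi(\der\C{E})$, defined on exact categories and exact functors, are not naturally weakly equivalent.
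\end{thm}

Finally, the second conjecture fails too. As in \cite{MR1}, a sequence of triangulated derivators is \emph{exact} if its value at each finite direct category is a short exact sequence of triangulated categories.

\begin{thm}\label{E}
There is an exact sequence of triangulated derivators $\der'\to\der\to\der''$ with
$$K_2(\der'')=0,\qquad K_1(\der')\cong\Z/2,\qquad K_1(\der)=0.$$
Hence $K(\der')\to K(\der)\to K(\der'')$ is not a homotopy fibration.
\end{thm}

Derivator $K$-theory is obtained by replacing each level of the $S_\bullet$-construction with its fundamental groupoid. It therefore kills the classes represented by higher homotopies between automorphisms. This observation goes back to \cite{TV}, and Waldhausen \cite{Wal1} showed that such classes are often non-trivial for simplicial rings. The step which leads to exact categories is Proposition \ref{retract}: the perfect modules over a bounded connective dg algebra form a retract of the perfect complexes over an ordinary algebra. For Theorem \ref{B} we apply Barwick's theorem of the heart \cite{Bar} to local systems on all finite complexes, and deduce that it survives levelwise truncation.

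We use $\infty$-categories as in \cite{HTT,Cis}, and refer to \cite{Wal2,Wei} for the standard theorems of $K$-theory. Complexes are graded homologically and modules are right modules.

\renewcommand{\theequation}{\thesection.\arabic{equation}}

\section{Derivator $K$-theory and Postnikov truncations}

In this section we put the comparison map in the form in which we will use it. Let $\C{S}$ be the $\infty$-category of spaces and $\tau_{\leq m}\colon\C{S}\to\C{S}$ the $m^{\text{th}}$ Postnikov truncation. We write $|X_\bullet|$ for the homotopy colimit of a simplicial space and $\C{C}^\simeq$ for the maximal $\infty$-groupoid in an $\infty$-category $\C{C}$.

\begin{defn}
Let $\C{C}$ be a small pointed $\infty$-category with finite colimits. Let $S_q\C{C}$ be the $\infty$-category of diagrams $(c_{ij})_{0\leq i\leq j\leq q}$ in $\C{C}$ such that $c_{ii}$ is zero and $c_{ij}\to c_{il}\to c_{jl}$ is a cofiber sequence for $i\leq j\leq l$. Put $X_q(\C{C})=(S_q\C{C})^\simeq$ and, for $m\geq1$,
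$$K(\C{C})=\Omega|X_\bullet(\C{C})|,\qquad K^{(m)}(\C{C})=\Omega|\tau_{\leq m}X_\bullet(\C{C})|.$$
Truncation induces homomorphisms between the homotopy groups of these spaces,
$$\mu^{(m)}_n\colon K_n(\C{C})\To K^{(m)}_n(\C{C}),$$
which are natural with respect to functors preserving finite colimits.
\end{defn}

The space $K^{(m)}(\C{C})$ is the $K$-theory of the $m$-derivator of $\C{C}$ in the sense of \cite{Rap}. Ordinary derivators correspond to $m=1$, as we now recall.

Let $\C{W}$ be a Waldhausen category with cylinders and a saturated class of weak equivalences. The $\mu_n$ are induced by the map
$$\Omega|wS_\bullet\C{W}|\To\Omega|i\ho S_\bullet\C{W}|\simeq K(\der\C{W}),$$
where $i$ denotes the subgroupoid of isomorphisms, see \cite{Gar2} and \cite[Section 2]{Mur}. Let $\C{C}$ be the $\infty$-categorical localization of $\C{W}$. It is pointed and has finite colimits, the localization of $S_q\C{W}$ is $S_q\C{C}$, and $|wS_q\C{W}|\simeq(S_q\C{C})^\simeq$, see \cite[Sections 7.5 and 7.6]{Cis}. Hence $i\ho S_q\C{W}$ is the fundamental groupoid of $X_q(\C{C})$, and $\mu_n=\mu_n^{(1)}$. For $\C{W}=C^b(\C{E})$ the $\infty$-category $\C{C}$ is stable with homotopy category $D^b(\C{E})$, and $\rho_n$ is the composite of $\mu_n$ with the Gillet--Waldhausen isomorphism.

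\begin{exm}
For a dg algebra $A$, let $\Perf(A)$ be the stable $\infty$-category of perfect dg modules. We write $K_n(A)$ and $K_n^{(m)}(A)$ for its $K$-groups. If $R$ is a ring then $\Perf(R)$ is the localization of $C^b(\proj(R))$. Thus $\rho_n$ for $\proj(R)$ is $\mu_n^{(1)}\colon K_n(R)\to K_n^{(1)}(R)$.
\end{exm}

Since $X_0(\C{C})$ is contractible, there is a natural map $\iota\colon\C{C}^\simeq= X_1(\C{C})\to K(\C{C})$. After translating to the base point, it induces homomorphisms
$$\sigma_c\colon\pi_n(\C{C}^\simeq,c)\To K_n(\C{C}),\qquad c\in\C{C}.$$
If $\C{C}$ is stable and $n\geq2$, the source is
$$\pi_n(\C{C}^\simeq,c)\cong\pi_{n-1}\Map(c,c)\cong\Hom_{\ho\C{C}}(\Sigma^{n-1}c,c),$$
naturally with respect to exact functors.

\begin{lem}\label{kill}
If $n>m$ then $\mu_n^{(m)}\sigma_c=0$ for all objects $c$.
\end{lem}

\begin{proof}
The composite of $\iota$ with $K(\C{C})\to K^{(m)}(\C{C})$ factors through $\tau_{\leq m}X_1(\C{C})$.
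\end{proof}

\section{A theorem of the heart for derivators}

Theorem \ref{B} is a special case of the following result.

\begin{thm}\label{heart}
Let $\C{C}$ be a small stable $\infty$-category with a bounded $t$-structure. Then $\mu_n^{(m)}$ is an isomorphism for all $n\geq0$ and $m\geq1$.
\end{thm}

For such a $\C{C}$, let $Z_q(\C{C})\subset X_q(\C{C})$ be the union of the components formed by the diagrams with all entries in the heart. The heart is an ordinary category, so $Z_q(\C{C})$ is a $1$-type. Barwick's theorem of the heart \cite[Theorem 6.1]{Bar}, an analogue of an earlier theorem of Neeman \cite{Nee}, says that
\begin{equation}\label{barwick}
|Z_\bullet(\C{C})|\To|X_\bullet(\C{C})|
\end{equation}
is an equivalence. In general, the property of being an equivalence on realizations is destroyed by levelwise truncation. The next lemma gives a condition under which it is preserved.

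\begin{lem}\label{absolute}
Let $Z_\bullet\to X_\bullet$ be a map of simplicial spaces such that
$$|\Map(T,Z_\bullet)|\To|\Map(T,X_\bullet)|$$
is an equivalence for every finite $CW$-complex $T$. Then $|F(Z_\bullet)|\to|F(X_\bullet)|$ is an equivalence for every functor $F\colon\C{S}\to\C{S}$ preserving filtered colimits.
\end{lem}

\begin{proof}
The functors preserving filtered colimits span a full subcategory $\C{U}$ of $\Fun(\C{S},\C{S})$ closed under colimits. Since $\C{S}$ is the Ind-completion of the $\infty$-category $\C{S}^{\mathrm{fin}}$ of finite complexes, restriction is an equivalence $\C{U}\simeq\Fun(\C{S}^{\mathrm{fin}},\C{S})$ \cite[5.3.5.10]{HTT}. Therefore $\C{U}$ is generated under colimits by the functors $\Map(T,-)$ with $T$ finite \cite[5.1.5.8]{HTT}. The conclusion holds for these generators by hypothesis. The class of functors for which it holds is closed under colimits, because these are computed pointwise and commute with realization.
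\end{proof}

\begin{proof}[Proof of Theorem \ref{heart}]
Let $T$ be a finite complex, regarded as an $\infty$-groupoid. The $\infty$-category $\Fun(T,\C{C})$ is stable and has a $t$-structure defined pointwise. Indeed, orthogonality holds because its mapping spaces are limits of mapping spaces in $\C{C}$, and the truncation triangles are obtained by composing with the truncation functors of $\C{C}$. This $t$-structure is bounded since $T$ has finitely many components.

Cofiber sequences are also detected pointwise, so $S_q\Fun(T,\C{C})\simeq\Fun(T,S_q\C{C})$. As $T$ is an $\infty$-groupoid, we obtain compatible equivalences of simplicial spaces
\begin{align*}
X_\bullet(\Fun(T,\C{C}))&\simeq\Map(T,X_\bullet(\C{C})),\\
Z_\bullet(\Fun(T,\C{C}))&\simeq\Map(T,Z_\bullet(\C{C})).
\end{align*}
Thus \eqref{barwick} for $\Fun(T,\C{C})$ is precisely the hypothesis of Lemma \ref{absolute} for the map $Z_\bullet(\C{C})\to X_\bullet(\C{C})$. The functor $\tau_{\leq m}$ preserves filtered colimits, since homotopy groups do. Hence both horizontal arrows in the square
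$$\xymatrix{|Z_\bullet(\C{C})|\ar[r]\ar[d]&|X_\bullet(\C{C})|\ar[d]\\
|\tau_{\leq m}Z_\bullet(\C{C})|\ar[r]&|\tau_{\leq m}X_\bullet(\C{C})|}$$
are equivalences. The left arrow is an equivalence because each $Z_q(\C{C})$ is a $1$-type, and therefore so is the right one.
\end{proof}

\section{The first relative homotopy group}

We now drop the $t$-structure and compute the first obstruction to agreement. Fix $m\geq1$. For a space $X$, let $\Pi(X)$ be the colimit of the abelian groups $\pi_{m+1}(X,x)$ over the fundamental groupoid of $X$.

\begin{defn}
For a small pointed $\infty$-category $\C{C}$ with finite colimits we put
$$V_m(\C{C})=\Coker\big[d_0-d_1+d_2\colon\Pi(X_2(\C{C}))\To\Pi(X_1(\C{C}))\big].$$
\end{defn}

If $\C{C}$ is stable, this group is generated by the morphisms $f\colon\Sigma^mc\to c$ in $\ho\C{C}$. The relations say that the class of $f$ is additive in $f$, is invariant under isomorphisms, and is additive on degree $m$ endomorphisms of objects of $\ho S_2\C{C}$.

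The case $m=1$ of the next theorem contains Theorem \ref{Cc}. The first assertion and the surjectivity of $\mu_{m+1}^{(m)}$ are due to Raptis \cite{Rap}. They are recovered in the course of the proof.

\begin{thm}\label{five}
The homomorphism $\mu_n^{(m)}$ is bijective for $n\leq m$, and there is an exact sequence
$$K_{m+2}(\C{C})\to K^{(m)}_{m+2}(\C{C})\to V_m(\C{C})\st{\sigma}\to K_{m+1}(\C{C})\to K^{(m)}_{m+1}(\C{C})\to0,$$
in which $\sigma$ is induced by the $\sigma_c$ and the first and fourth arrows are the comparison maps.
\end{thm}

\begin{proof}
Write $X_q=X_q(\C{C})$ and $Y_q=\tau_{\leq m}X_q$, and regard maps as pairs by means of mapping cylinders. The pair $(Y_q,X_q)$ is $(m+1)$-connected and $\pi_{m+2}(Y_q,X_q,x)\cong\pi_{m+1}(X_q,x)$. The relative Hurewicz theorem \cite[Theorem 4.37]{Hat}, applied to each component, gives
$$H_j(Y_q,X_q)=0\quad\text{for }j\leq m+1,\qquad H_{m+2}(Y_q,X_q)\cong\Pi(X_q).$$
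Consider the skeletal spectral sequence
$$E^1_{q,j}=H_j(Y_q,X_q)\Longrightarrow H_{q+j}(|Y_\bullet|,|X_\bullet|).$$
Its column $q=0$ vanishes since $X_0$ is contractible. Hence the abutment is zero in degrees $\leq m+2$, and in degree $m+3$ it is $E^2_{1,m+2}=V_m(\C{C})$.

Truncation and realization preserve finite products, so the coproduct of $\C{C}$ makes $|X_\bullet|\to|Y_\bullet|$ a map of connected $E_\infty$-spaces, i.e.\ an infinite loop map. In particular the fundamental groups are abelian, so the map is bijective on $\pi_1=H_1$, and $\pi_1$ acts trivially on the relative homotopy groups. The relative Hurewicz theorem now yields
$$\pi_j(|Y_\bullet|,|X_\bullet|)=0\quad\text{for }j\leq m+2,\qquad\pi_{m+3}(|Y_\bullet|,|X_\bullet|)\cong V_m(\C{C}).$$
The theorem follows from the homotopy exact sequence of this pair, once we identify the boundary map with $\sigma$ up to sign.

Let $f\in\pi_{m+1}(X_1,c)$ and extend it to $\bar f\colon(D^{m+2},S^{m+1})\to(Y_1,X_1)$. The corresponding element of $E^2_{1,m+2}$ is the relative homology class of the map $[0,1]\times D^{m+2}\to|Y_\bullet|$ adjoint to
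$$(D^{m+2},S^{m+1})\st{\bar f}\To(Y_1,X_1)\To(\Omega|Y_\bullet|,\Omega|X_\bullet|).$$
Translation by the loop $\iota(c)^{-1}$ concatenates the adjoint with a map into $|X_\bullet|$, so it does not change that homology class. The translated map represents an element of $\pi_{m+3}(|Y_\bullet|,|X_\bullet|)$ whose boundary is $\sigma_c(f)$, up to a universal sign.
\end{proof}

The following example is not needed later. It shows that surjectivity already fails for a ring with four elements.

\begin{exm}
Let $R=\F_2[\varepsilon]/(\varepsilon^2)$. Given a matrix $g$ over $R$, let $g'$ be its image under the derivation $\partial/\partial\varepsilon$. Let $(C,d)$ be a bounded complex of finitely generated free $R$-modules with chosen bases. Differentiating $d^2=0$ we see that $d'$ is a chain map of degree $-1$. Differentiating $gd=dg$ we see that $d'$ commutes up to homotopy with any chain map $g$ between such complexes. Therefore, for $f\colon\Sigma C\to C$, the trace $\tr(fd')\in R$ depends only on the isomorphism class of $(C,f)$ in the homotopy category. It is additive in $f$.

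An object of $S_2\Perf(R)$ is represented by a degreewise split inclusion of such complexes, and a degree $1$ endomorphism of it by a chain map preserving the subcomplex. In adapted bases $f$ and $d'$ are then block triangular. So $\tr(fd')$ defines a homomorphism $V_1(\Perf(R))\to R$. If $C=(R\st{\varepsilon}\to R)$ and $f$ is multiplication by $\varepsilon$ from the second term to the first, then $\tr(fd')=\varepsilon\neq0$. But $K_2(R)=0$ \cite{DS}. By Theorem \ref{five}, $\rho_3$ is not surjective for $\proj(R)$.
\end{exm}

\section{From dg algebras to ordinary algebras}\label{dg}

In this section $A$ is a dg algebra over a field $k$, concentrated in degrees $0,\dots,m$. We construct an ordinary algebra $R(A)$ such that $\Perf(A)$ is a retract of $\Perf(R(A))$. The construction presents $A$ as a derived quotient of $R(A)$ by an idempotent, in the sense of \cite{BCL}. For a different use of Auslander-type algebras in the study of dg algebras see \cite{Orl}.

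Let $\C{M}$ be the abelian category of dg $A$-modules concentrated in degrees $0,\dots,m$, with $A$-linear chain maps of degree $0$ as morphisms. Put $P_0=A$ and $e_0=1$. For $1\leq j\leq m$, consider the acyclic dg module $e_jA\oplus(de_j)A$ freely generated by an element $e_j$ of degree $j$. Its elements of degree $>m$ and their boundaries span an acyclic dg submodule. Let $P_j$ be the quotient. Then $P_1,\dots,P_m$ are acyclic, and evaluation at $e_j$ is a bijection
\begin{equation}\label{rep}
\Hom_{\C{M}}(P_j,M)\cong M_j,\qquad M\in\C{M},\quad0\leq j\leq m.
\end{equation}
For $1\leq j\leq m$ we define $a_j\colon P_{j-1}\to P_j$ by $a_j(e_{j-1})=de_j$. Notice that $a_{j+1}a_j=0$.

\begin{defn}
We put $R(A)=\End_{\C{M}}(P_0\oplus\cdots\oplus P_m)$.
\end{defn}

This algebra is finite-dimensional if $A$ is. We identify $\proj(R(A))$ with the full subcategory of $\C{M}$ formed by the direct summands of finite sums of the $P_j$. A bounded complex $(C,\partial)$ in this category has a total dg $A$-module $\Tot C=\bigoplus_i\Sigma^iC_i$, with differential $\partial+(-1)^id$ on $C_i$. This defines a dg functor sending $P_0$ to $A$ and the other $P_j$ to acyclic modules. Hence it induces an exact functor
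$$\Tot\colon\Perf(R(A))\To\Perf(A).$$
Let $Q$ be the complex with $P_j$ in degree $-j$ and differentials $(-1)^{j-1}a_j$,
$$Q=(P_0\To P_1\To\cdots\To P_m).$$

\begin{prop}\label{retract}
We have $\Tot Q\simeq A$, and $\Tot$ restricts to an equivalence from the thick subcategory generated by $Q$ to $\Perf(A)$. In particular $\Tot$ has an exact section.
\end{prop}

\begin{proof}
The signs have been chosen so that $e=e_0+\cdots+e_m$ is a $0$-cycle in $\Tot Q$. The projection $Q\to P_0$ induces a map $\Tot Q\to A$ which sends $e$ to $1$. It is a quasi-isomorphism since $P_1,\dots,P_m$ are acyclic. Therefore, for any bounded complex $C$ in $\proj(R(A))$, the second arrow in
$$\Hom_{\ho\Perf(R(A))}(Q,C)\st{\Tot}\To\Hom_{\ho\Perf(A)}(\Tot Q,\Tot C)\To H_0(\Tot C),$$
given by evaluation at $e$, is bijective. The composite is induced by the chain map $g\mapsto(\Tot g)(e)$ from the complex of morphisms $Q\to C$ to $\Tot C$. In degree $r$ this chain map is
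$$\bigoplus_{j=0}^m\Hom_{\C{M}}(P_j,C_{r-j})\To\bigoplus_{j=0}^m(C_{r-j})_j,$$
which is bijective by \eqref{rep}. So the first arrow is bijective for all $C$, and it follows that $\Tot$ is fully faithful on the thick subcategory generated by $Q$. This subcategory is idempotent complete, so its essential image is thick. The image contains $A$, hence it is all of $\Perf(A)$.
\end{proof}

\begin{exm}\label{cycle}
Let $n\geq2$ and $A=k\oplus k\eta$, with $\eta$ of degree $m=n-1$, $\eta^2=0$ and $d=0$. For $j\geq1$ the module $P_j$ has basis $e_j,de_j$. Define $a_0\colon P_{n-1}\to P_0$ by $a_0(e_{n-1})=\eta$. By \eqref{rep}, the identities and the morphisms
$$a_j\colon P_{j-1}\To P_j,\qquad j\in\Z/n,$$
form a basis of $R(A)$, and $a_{j+1}a_j=0$ for all $j\in\Z/n$. Thus $R(A)$ is the path algebra of an oriented cycle with $n$ vertices modulo all paths of length two. We denote it by $N_n$.
\end{exm}

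\section{Proof of Theorem \ref{A}}

Theorem \ref{A} follows from the case $m=1$ of the next result.

\begin{thm}\label{sharp}
Let $k$ be a field, $\Lambda=k[x,y]/(x,y)^2$ and $m\geq1$.
\begin{enumerate}
\item For all $n\geq m+1$, the kernel of $\mu_n^{(m)}\colon K_n(\Lambda)\to K_n^{(m)}(\Lambda)$ contains a copy of the additive group of $k$.
\item There is a $k$-algebra $R$ such that $\mu_n^{(m)}\colon K_n(R)\to K_n^{(m)}(R)$ is not surjective for any $n\geq m+2$. If $k$ has positive characteristic, $R$ can be taken to be a finite-dimensional algebra over an extension field of $k$.
\end{enumerate}
\end{thm}

We begin with injectivity. The following lemma is a special case of a computation of Waldhausen \cite[Proposition 1.2]{Wal1}. We include a proof because we need the statement for the specific map $\sigma$.

\begin{lem}\label{wald}
Let $A=k\oplus k\eta$ be as in Example \ref{cycle}. Then the homomorphism $\sigma_A\colon k\eta=\pi_n(\Perf(A)^\simeq,A)\to K_n(A)$ is injective.
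\end{lem}

\begin{proof}
Let $BGL(A)$ be the homotopy colimit over $r$ of the components of the free modules $A^r$ in $\Perf(A)^\simeq$. The translates of $\iota$ define a map from $BGL(A)$ to the base point component of $K(A)$. This map is a plus construction \cite[VI.7]{EKMM}, hence an isomorphism on integral homology.

The map $BGL(A)\to BGL(k)$ has a section. Its fiber is an Eilenberg--Mac Lane space $K(M,n)$, where $M=\bigcup_rM_r(k)$ and $GL(k)$ acts on $M$ by conjugation. In the Serre spectral sequence, the only differential which could hit $E^2_{0,n}=H_0(GL(k),M)$ starts in the bottom row, and it vanishes because of the section. So $H_0(GL(k),M)$ injects into $H_n(BGL(A))$. For $\lambda\in k$, the Hurewicz image of $\sigma_A(\lambda\eta)$ is the class of the matrix $\operatorname{diag}(\lambda,0,0,\dots)$. The trace shows that this class is non-zero if $\lambda\neq0$.
\end{proof}

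\begin{prop}\label{symbol}
For each $n\geq2$ there is an object $C$ in $\Perf(\Lambda)$ such that the image of $\sigma_C\colon\pi_n(\Perf(\Lambda)^\simeq,C)\to K_n(\Lambda)$ contains a copy of $k$.
\end{prop}

\begin{proof}
Consider the complex $Q$ over $N=N_n$. By Proposition \ref{retract}, $\Tot$ identifies $\pi_n(\Perf(N)^\simeq,Q)$ with $k\eta$. By Lemma \ref{wald} and naturality, $\sigma_Q\colon k\eta\to K_n(N)$ is injective.

Put $\ell_0=y$ and $\ell_j=x$ for $0\neq j\in\Z/n$. We define $k$-linear functors
$$\proj(N)\st{F}\To\proj(\Lambda)\st{G}\To\proj(N)$$
by $F(P_j)=\Lambda$, $F(a_j)=\ell_j$ and
$$G(\Lambda)=\bigoplus_{j\in\Z/n}P_j,\qquad G(y)=a_0,\qquad G(x)=\sum_{j\neq0}a_j.$$
They are well defined since the radicals of $N$ and $\Lambda$ both have square zero. We have $GF\cong\bigoplus_{s\in\Z/n}G_s$, where
$$G_s(P_j)=P_{j+s},\qquad G_s(a_j)=\begin{cases}a_{j+s},&\text{if }\ell_{j+s}=\ell_j,\\0,&\text{otherwise.}\end{cases}$$
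The functor $G_0$ is the identity. If $s\neq0$ then $G_s(a_0)=0$, so $G_s$ factors through $\proj(N/(a_0))$. The quiver of the finite-dimensional algebra $N/(a_0)$ has no oriented cycles. Hence this algebra has finite global dimension and $\Perf(N/(a_0))$ has a bounded $t$-structure. By Theorem \ref{heart} and Lemma \ref{kill}, all the maps $\sigma_c$ into $K_n(N/(a_0))$ are zero. Therefore $(G_s)_*\sigma_Q=0$ for $s\neq0$, and
$$G_*F_*\sigma_Q=\sum_s(G_s)_*\sigma_Q=\sigma_Q.$$
So $F_*\sigma_Q$ is injective. It factors through $\sigma_C$ for $C=F(Q)$.
\end{proof}

\begin{rem}
Up to signs, $C$ is the complex $\Lambda\st{x}\to\cdots\st{x}\to\Lambda$ with $n$ terms, and the relevant morphisms $\Sigma^{n-1}C\to C$ are the scalar multiples of $y$, going from the last term to the first. For $n=2$ the functor $F$ lifts to $\proj(k[x,y]/(xy))$. Hence $\rho_2$ also fails to be injective for the reduced ring $k[x,y]/(xy)$.
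\end{rem}

We now turn to surjectivity. The idea is that units which commute only up to homotopy still define a symbol in derivator $K$-theory. Let $L=k(t_1,t_2,\dots)$ be the field of rational functions in countably many variables, with the derivations $\theta_i=t_i\,\partial/\partial t_i$.

\begin{defn}
Let $B$ be the dg $k$-algebra with $B_i=L\times L$ for $0\leq i\leq m$ and $B_i=0$ otherwise, whose structure is given as follows. We write $(u,v)_i$ for the elements of $B_i$. For $i,j\geq1$ we set $B_iB_j=0$ and
\begin{align*}
d(u,v)_i&=(0,u)_{i-1},\\
(u,v)_0(u',v')_0&=(uu',\,uv'+vu'+\theta_1(u)\theta_2(u'))_0,\\
(u,v)_0(u',v')_i&=(uu',\,uv')_i,\\
(u,v)_i(u',v')_0&=(uu',\,vu'+u\,\theta_{i+2}(u'))_i.
\end{align*}
\end{defn}

The ring $B_0$ is the square-zero extension of $L$ defined by the Hochschild cocycle $\theta_1\smile\theta_2$. For $i\geq1$, $B_i$ is the self-extension of the $L$-bimodule $L$ defined by $\theta_{i+2}$. The differential is a map of $B_0$-bimodules with $d^2=0$, and $d(B_1)$ annihilates $B_i$ for $i\geq1$. So $B$ is indeed a dg algebra. Its homology is $L$ in degrees $0$ and $m$, and zero elsewhere. We denote the projection onto $H_0(B)$ by $\pr\colon B\to L$ and write $\bar w=\pr(w)$.

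Let $HH_*$ be Hochschild homology over $k$. Since $L$ is commutative and the $\theta_i$ are derivations, there is a well-defined homomorphism
$$\varphi\colon HH_n(L)\To L,\qquad u_0\otimes\cdots\otimes u_n\mapsto u_0\,\theta_1(u_1)\cdots\theta_n(u_n).$$

\begin{lem}\label{hh}
If $n\geq m+2$ then $\varphi$ vanishes on the image of $\pr_*\colon HH_n(B)\to HH_n(L)$.
\end{lem}

\begin{proof}
Let $b$ be the Hochschild boundary and $d$ the internal differential of $B^{\otimes(q+1)}$. An $n$-cycle consists of elements $z_q\in B^{\otimes(q+1)}$ of internal degree $n-q$, $0\leq q\leq n$, such that $bz_q=\pm dz_{q-1}$.

Let $g_i,h_i\colon B\to L$ be the first and second coordinates on $B_i$, extended by zero to the other degrees. In particular $g_{m+1}=0$. The definition of $B$ gives $h_id=g_{i+1}$ and
\begin{equation}\label{cob}
\bar w\,h_i(w')-h_i(ww')+h_i(w)\,\bar w'=
\begin{cases}-\theta_1(\bar w)\,\theta_2(\bar w'),&i=0,\\-g_i(w)\,\theta_{i+2}(\bar w'),&1\leq i\leq m.\end{cases}
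\end{equation}
Consider the following $k$-linear maps with values in $L$:
\begin{align*}
\varphi_0(w_0\otimes\cdots\otimes w_n)&=\bar w_0\prod_{j=1}^n\theta_j(\bar w_j),\\
\varphi_i(w_0\otimes\cdots\otimes w_{n-i})&=\bar w_0\,g_i(w_1)\prod_{j=2}^{n-i}\theta_{i+j}(\bar w_j),&&1\leq i\leq m+1,\\
\psi_i(w_0\otimes\cdots\otimes w_{n-i-1})&=\bar w_0\,h_i(w_1)\prod_{j=2}^{n-i-1}\theta_{i+j+1}(\bar w_j),&&0\leq i\leq m.
\end{align*}
They make sense because $n\geq m+2$. We claim that
$$\psi_id=\varphi_{i+1},\qquad\psi_ib=-\varphi_i,\qquad0\leq i\leq m.$$
No Koszul signs occur here, since at most one factor of a contributing tensor has positive degree. The first equation follows from $\pr d=0$ and $h_id=g_{i+1}$. For the second, notice that $\psi_i$ is $\bar w_0$ times the cup product of the Hochschild $1$-cochain $h_i$ with the $1$-cocycles $\theta_{i+3}\pr,\dots,\theta_n\pr$. As $L$ is commutative, $\psi_ib$ is $\bar w_0$ times the coboundary of this cup product. That coboundary is obtained by replacing $h_i$ with its own coboundary \eqref{cob}, which proves the claim.

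Consequently
$$\varphi_i(z_{n-i})=-\psi_i(bz_{n-i})=\pm\psi_i(dz_{n-i-1})=\pm\varphi_{i+1}(z_{n-i-1}),\qquad0\leq i\leq m.$$
Since $\varphi_{m+1}=0$ we get $\varphi_0(z_n)=0$, and $\varphi_0(z_n)$ is the value of $\varphi$ on the image of the cycle.
\end{proof}

We will use the Dennis trace, see \cite[Section 8.4]{Lod} and \cite{DGM}. It is a map of spectra from $K$-theory to Hochschild homology, natural in the connective dg $k$-algebra. For the field $L$, its restriction along $\iota$ to the classifying space of $L^\times$ is induced by the simplicial map
\begin{equation}\label{dennis}
[u_1|\cdots|u_q]\mapsto(u_1\cdots u_q)^{-1}\otimes u_1\otimes\cdots\otimes u_q.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
Part (1) follows from Proposition \ref{symbol} and Lemma \ref{kill}.

For part (2) we take $R=R(B)$. If $k$ has characteristic $p>0$ then $\theta_1,\dots,\theta_{m+2}$ are linear over
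$$k'=k(t_1^p,\dots,t_{m+2}^p,t_{m+3},t_{m+4},\dots),$$
and $[L:k']=p^{m+2}$. In that case $B$, and hence $R$, is a finite-dimensional $k'$-algebra. By Proposition \ref{retract}, the comparison map for $B$ is a retract of the one for $R$. So it is enough to show that $\mu_n^{(m)}\colon K_n(B)\to K_n^{(m)}(B)$ is not surjective for $n\geq m+2$.

Write $X_\bullet(B)$ and $X_\bullet(L)$ for the simplicial spaces associated to $\Perf(B)$ and $\Perf(L)$. The component of $L$ in $X_1(L)$ is the classifying space of $L^\times$. Let $\mathbb{T}$ be the $n$-torus, i.e.\ the classifying space of $\Z^n$, and let $t\colon\mathbb{T}\to X_1(L)$ be the map defined by the units $t_1,\dots,t_n$. The component of $B$ in $X_1(B)$ has fundamental group $L^\times$, and $\pi_i=H_{i-1}(B)=0$ for $2\leq i\leq m$. So $\pr$ identifies its $m^{\text{th}}$ truncation with the classifying space of $L^\times$. We obtain a homotopy commutative square
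$$\xymatrix{\mathbb{T}\ar[r]^-{\tilde t}\ar[d]_t&\tau_{\leq m}X_1(B)\ar[d]^{\pr}\\X_1(L)\ar[r]&\tau_{\leq m}X_1(L).}$$

The suspension $\Sigma(\mathbb{T}_+)$ is homotopy equivalent to a wedge of spheres. Hence there is a map $s\colon S^{n+1}\to\Sigma(\mathbb{T}_+)$ whose Hurewicz image is the suspended fundamental class of $\mathbb{T}$. The maps $t$ and $\tilde t$ induce
$$\Sigma(\mathbb{T}_+)\To|X_\bullet(L)|,\qquad\Sigma(\mathbb{T}_+)\To|\tau_{\leq m}X_\bullet(B)|.$$
Composing with $s$ we get classes $\beta\in K_n(L)$ and $\gamma\in K_n^{(m)}(B)$ such that $\pr_*\gamma=\mu_n^{(m)}\beta$.

Since the Dennis trace is a map of spectra, $\tr\beta\in HH_n(L)$ is the image of the fundamental class in $H_n(\Z^n)$ under the linear extension of \eqref{dennis}. That is,
$$\tr\beta=\pm\sum_{\omega\in\mathfrak{S}_n}\operatorname{sgn}(\omega)\,(t_1\cdots t_n)^{-1}\otimes t_{\omega(1)}\otimes\cdots\otimes t_{\omega(n)}.$$
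As $\theta_i(t_j)=\delta_{ij}t_j$, we have $\varphi(\tr\beta)=\pm1$.

Suppose that $\gamma=\mu_n^{(m)}\alpha$ for some $\alpha\in K_n(B)$. Then $\mu_n^{(m)}\pr_*\alpha=\mu_n^{(m)}\beta$, so $\pr_*\alpha=\beta$ by Theorem \ref{heart} applied to $\Perf(L)$. Lemma \ref{hh} now gives $\varphi(\tr\beta)=\varphi(\pr_*\tr\alpha)=0$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{D} and \ref{E}}

Let $\Ex$ be the category of small exact categories with a chosen zero object and exact functors preserving it. Let $\Der$ be the category of small triangulated derivators and strict exact morphisms. We will only use functoriality on these two categories. As a model for $K\colon\Ex\to\C{S}$ we take $\Omega|s_\bullet\C{E}|$, where $s_q\C{E}$ is the set of objects of $S_q\C{E}$, see \cite[1.4 and 1.9]{Wal2}.

The obstruction in the next proof is of the kind used by To\"en and Vezzosi \cite{TV}, and the simplicial derivator $\mathbb{I}_\bullet$ is taken from Muro and Raptis \cite{MR2}.

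\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $\nu\colon K\to\Phi\circ\der$ is an equivalence in $\Fun(\Ex,\C{S})$. Any zigzag of natural weak equivalences gives rise to such a $\nu$. Let $\C{E}=\proj(\Lambda)$ and $\C{W}=C^b(\C{E})$. We are going to show that $\iota\colon|w\C{W}|\to K(\C{W})$ factors up to homotopy through a $1$-type, which contradicts Proposition \ref{symbol}.

Let $\C{F}_r$ be the exact category of strings $C^0\to\cdots\to C^r$ of quasi-isomorphisms in $\C{W}$. A sequence in $\C{F}_r$ is exact if it is exact at each vertex and in each degree. This defines a simplicial object $\C{F}_\bullet$ in $\Ex$, and $s_q\C{F}_r$ is the set of $r$-simplices of the nerve of $wS_q\C{W}$. Loop spaces commute with the realization of connected pointed spaces, so
$$|K(\C{F}_\bullet)|\simeq K(\C{W}).$$
Under this identification $K(\C{E})\to K(\C{F}_0)\to|K(\C{F}_\bullet)|$ is the Gillet--Waldhausen equivalence.

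For a finite direct category $I$, let $\mathbb{I}_r(I)$ be the category of strings of $r$ composable isomorphisms in $\der\C{E}(I)$, with all maps of strings as morphisms. Then $\mathbb{I}_\bullet$ is a simplicial object in $\Der$ with $\mathbb{I}_0=\der\C{E}$, and all its faces and degeneracies are equivalences. By the hypothesis on $\Phi$, we have $\Phi(\der\C{E})\simeq|\Phi(\mathbb{I}_\bullet)|$.

Taking total complexes of bounded double complexes defines exact functors $C^b(\C{F}_r)\to\C{F}_r$, which send quasi-isomorphisms to vertexwise quasi-isomorphisms. They induce a map $\der\C{F}_\bullet\to\mathbb{I}_\bullet$ of simplicial objects in $\Der$, and the composite $\der\C{E}\to\der\C{F}_0\to\mathbb{I}_0$ is the identity. Hence the map
$$\bar\nu\colon|K(\C{F}_\bullet)|\st{\nu}\To|\Phi(\der\C{F}_\bullet)|\To|\Phi(\mathbb{I}_\bullet)|\simeq\Phi(\der\C{E})$$
restricts to $\nu_{\C{E}}$ along the Gillet--Waldhausen equivalence. So $\bar\nu$ is an equivalence.

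Let $\C{Z}$ be the exact category of the abelian groups $\Z^j$, $j\geq0$. By the Yoneda lemma, the point $[\Z]\in K(\C{Z})$ and its image under $\nu$ determine natural transformations $\Ex(\C{Z},-)\to K$ and $\Der(\der\C{Z},-)\to\Phi$ which are compatible with $\nu$. We obtain a homotopy commutative square
$$\xymatrix{|\Ex(\C{Z},\C{F}_\bullet)|\ar[r]\ar[d]&|K(\C{F}_\bullet)|\ar[d]^{\bar\nu}_\simeq\\
|\Der(\der\C{Z},\mathbb{I}_\bullet)|\ar[r]&|\Phi(\mathbb{I}_\bullet)|.}$$
The simplicial set $\Ex(\C{Z},\C{F}_\bullet)$ is the nerve of the category of zero-preserving additive functors $\C{Z}\to\C{W}$ and natural quasi-isomorphisms. Evaluation at $\Z$ is an equivalence from this category to $w\C{W}$, and it identifies the upper arrow with $\iota$. The simplicial set $\Der(\der\C{Z},\mathbb{I}_\bullet)$ is the nerve of the groupoid of strict exact morphisms $\der\C{Z}\to\der\C{E}$ and invertible modifications. Thus the lower left corner is a $1$-type, as required.
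\end{proof}

\begin{rem}
Invariance under equivalences is an essential hypothesis. A $K$-theory of derivators which lacks this invariance and agrees with Waldhausen's is constructed in \cite{MR2}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{E}]
Let $k=\F_2$ and $k[\varepsilon]$ the ring of dual numbers. Let $\Gamma$ be the Auslander algebra $\End_{k[\varepsilon]}(k\oplus k[\varepsilon])$. The category $\proj(\Gamma)$ is generated by two objects $P_0,P_1$ and two morphisms $a_1\colon P_0\to P_1$, $a_0\colon P_1\to P_0$, subject to the single relation $a_0a_1=0$. The algebra $\Gamma$ has global dimension $2$ and two simple modules, each with endomorphism ring $k$. By resolution and d\'evissage $K_n(\Gamma)\cong K_n(\F_2)^2$, which is zero for $n=1,2$.

Let $\C{C}=\Perf(\Gamma)$, let $\C{C}'\simeq\Perf(k[\varepsilon])$ be the thick subcategory generated by $P_1$, and let $\C{C}''=\C{C}/\C{C}'$. Denote by $\der'\to\der\to\der''$ the associated sequence of triangulated derivators. We first check that it is exact. The $\infty$-category $\C{C}''$ is the localization of $C^b(\proj(\Gamma))$ at the maps with cone in $\C{C}'$, and these maps form a saturated class of weak equivalences. For $I$ a finite direct category, $\der'(I)$ is the thick subcategory of $\der(I)$ formed by the diagrams with values in $\C{C}'$. The category $\der''(I)$ is obtained from $C^b(\proj(\Gamma))^{I^{\mathrm{op}}}$ by inverting the maps with cone in $\der'(I)$. Every morphism of $\der(I)$ is the composite of a map of diagrams and the inverse of a quasi-isomorphism, so $\der''(I)$ is the Verdier quotient $\der(I)/\der'(I)$.

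Since $\mu_1$ is bijective, $K_1(\der)=0$ and $K_1(\der')\cong k[\varepsilon]^\times\cong\Z/2$. By Waldhausen's fibration theorem \cite[1.6.4]{Wal2},
$$K_2(\C{C}'')\cong K_1(\C{C}')\cong\Z/2.$$
In view of Theorem \ref{five}, in order to prove that $K_2(\der'')=0$ it suffices to find a morphism $f\colon\Sigma c\to c$ in $\ho\C{C}''$ with $\sigma_c(f)\neq0$.

Imposing the further relation $a_1a_0=0$ on $\Gamma$ gives the algebra $N_2=R(A)$ of Example \ref{cycle}, where $A=k\oplus k\eta$ and $\eta$ has degree $1$. The composite
$$\Perf(\Gamma)\To\Perf(N_2)\st{\Tot}\To\Perf(A)$$
kills $P_1$, so it induces an exact functor $U\colon\C{C}''\to\Perf(A)$. The complex $Q=(P_0\st{a_1}\to P_1)$ of Section \ref{dg} is defined over $\Gamma$, and $U(Q)\simeq A$. The projection $\kappa\colon Q\to P_0$ becomes invertible in $\C{C}''$. Since $a_0a_1=0$, the morphism $a_0$ defines a chain map $\Sigma Q\to P_0$. Put
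$$f=\kappa^{-1}a_0\colon\Sigma Q\To Q.$$
The map $\Tot(a_0)$ sends the cycle $e=e_0+e_1$ to $\eta$, so $U(f)\neq0$. By Lemma \ref{wald}, $U_*\sigma_Q(f)=\sigma_{U(Q)}(U(f))\neq0$. Therefore $\sigma_Q(f)\neq0$.
\end{proof}

\end{document}
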